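\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\CE{{\mathcal E}}
\def\CF{{\mathcal F}}
\def\CK{{\mathcal K}}
\def\CL{{\mathcal L}}
\def\pp{{\mathfrak p}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Multiplication in finite fields by circuits of linear size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We prove that for every finite field $\FF_q$ and every $n$, the field
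$\FF_{q^n}$ has an $\FF_q$-basis in which multiplication is computed by
a circuit of size $O(n)$ and depth $O(\log n)$.  All operations are
counted, and the constants depend only on the characteristic.  In
particular, in a suitable basis, two elements of $\FF_{2^n}$ can be
multiplied with $O(n)$ Boolean gates.  Both bounds are optimal up to the
constants.

The field is realized as a residue field on an \'etale cover of a
unitary Shimura surface in characteristic $p$.  The supersingular locus
of this surface is an ample union of rational curves, each of which
splits completely in the cover, so functions on the cover are the
solutions of a sparse linear system.  We solve this system in a linear
number of steps, using Frobenius to embed it in the corresponding system
for a cover of smaller degree.

\medskip
\noindent
2020 MSC Classification: 68Q06, 11T30, 14G35

\section{Introduction}

Choose a basis of $\FF_{q^n}$ over $\FF_q$.  The coordinates of a
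product are then $n$ bilinear forms in the coordinates of the two
factors, and a basic problem of algebraic complexity is to determine how
many operations in $\FF_q$ it takes to evaluate them.  We are free to
choose the basis, provided that we use the same one for the inputs and
the output, so that multiplications can be composed.  Addition takes $n$
operations in any basis.  Is there a basis in which multiplication costs
only a constant times as much?

The classical approach uses a basis of powers of one element, together
with the fast Fourier transform.  The algorithms of
Sch\"onhage~\cite{Sch} and Cantor--Kaltofen~\cite{CK} take
$O(n \log n \log\log n)$ operations.  For fixed $q$, Harvey and van der
Hoeven obtain $O(n \log n \cdot 4^{\log^* n})$ bit operations~\cite{HH1},
and $O(n \log n)$ under a hypothesis on primes in arithmetic
progressions~\cite{HH2}.  Very recently a small power of $\log n$ has
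been saved in the Fourier transform over the complex numbers~\cite{OAI}.

A second approach, due to D.~V. and G.~V.~Chudnovsky~\cite{CC}, regards
$\FF_{q^n}$ as the residue field of a point on a curve with many points
of small degree, and multiplies by evaluation and interpolation.  It
shows that $O(n)$ products of two variable quantities
suffice (see~\cite{STV} and the survey~\cite{survey}).  But evaluation and
interpolation are given by dense matrices, and applying these directly
takes on the order of $n^2$ additions and multiplications by constants.
The problem of controlling this linear part of the algorithm was raised
in~\cite{ABBR} and studied in~\cite{BBD}.  Couveignes and
Ezome~\cite{CE} express it through convolutions, and obtain a total of
$n(\log n)^{2+o(1)}$ operations in any normal basis.  To our knowledge,
every published upper bound for the total cost, in any basis, is
superlinear.

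Here we answer the question affirmatively.  We show
(Theorem~\ref{thm:main}) that {\em for every $q$ and every $n \geq 2$
there is a basis of $\FF_{q^n}$ over $\FF_q$ in which multiplication has
a circuit of size at most $cn$ and depth at most $c \log n$}, where $c$
depends only on the characteristic $p$.

Our algorithm is of Chudnovsky type, and the work lies in making its
linear part fast.  Curves with many points of small degree can be found
in towers of Shimura curves, where the supersingular points split
completely~\cite{Ih}.  We use the analogous phenomenon one dimension
higher.  On a suitable Shimura surface $X$ the supersingular locus is the
support of an ample divisor $Y$, and by a theorem of Helm~\cite{He} its
components are projective lines.  They therefore split in a tower of
\'etale covers $X_m$ of $X$, which we construct in
section~\ref{sec:tower}.  A function on $X_m$ with poles along $Y$ can
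be recorded by its expansions, to a fixed order, along these lines.  The
only conditions on the expansions are that they agree where two lines
cross.  This has no counterpart on a curve, where the conditions
on expansions at a finite set of points come from global differentials.

We are thus led to a sparse linear system attached to $X_m$.  Two facts
allow us to solve it quickly.  First, raising the order of the poles or
the precision of the expansions does not make the system any harder: the
enlarged system reduces, by local operations, to a {\em single} instance
of the original one.  Second, a function on $X_m$ amounts to a bounded
number of functions on $X_{m-1}$, and a power of Frobenius packs these
into one function on $X_{m-1}$ with larger poles, much as in Kronecker
substitution.  The system for $X_m$ therefore reduces to one instance of
the system for $X_{m-1}$, and the total cost is a geometric series.  This
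argument occupies sections~\ref{sec:uniform} and~\ref{sec:patching}.  In
sections~\ref{sec:curve} and~\ref{sec:mult} we pass to a curve on $X_m$,
and find coordinates, without redundancy, on a residue field of any
prescribed degree.

The shape of the recursion, with one smaller instance placed between two
sparse maps, is that of Spielman's codes with linear-size
encoders~\cite{Sp}.  Such codes were used in~\cite{IKOS} to obtain
pairwise independent hashing in linear size, by avoiding field
multiplication.  Our sparse system is a code in the sense of
Tanner~\cite{Ta}, whose local constraints are of Reed--Solomon type;
related codes appear in~\cite{KT} and~\cite{GJ}.

The result has two limitations.  The basis is supplied by the
construction, and we have no linear bound for converting it to a basis
of powers, so we prove nothing about multiplying polynomials given by
their coefficients.  Also, the theorem asserts the existence of
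circuits.  We do not estimate the cost of finding them, or the size of
the constant $c$.

\section{Circuits and a tower of surfaces} \label{sec:tower}

A {\em circuit} over a field is a directed acyclic graph whose gates add
two values, multiply two values, or multiply a value by a constant of the
field.  Its {\em size} is the number of gates, and its {\em depth} is the
length of a longest path.

Fix a prime $p$.  The following statement contains all that we need from
the theory of Shimura varieties.

\begin{proposition} \label{prop:tower}
There exist smooth, projective, geometrically connected surfaces
$X = X_0, X_1, X_2, \dots$ over $\FF_p$, finite \'etale maps
$X_m \to X_{m-1}$, an effective ample divisor $Y$ on $X$, an integer
$\kappa$, and a finite extension $k$ of $\FF_p$, such that:
\begin{enumerate}
\item The degree of $X_m \to X_{m-1}$ lies between $2$ and $\kappa$.
\item Over $k$ we have $Y = Y_1 + Y_2$, where $Y_1$ and $Y_2$ are
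effective and have no common component, and the support of each $Y_i$ is
a disjoint union of copies of $\PP^1_k$.
\item Over $k$, the preimage in $X_m$ of each irreducible component
$\Gamma$ of $Y$ is a disjoint union of curves mapping isomorphically to
$\Gamma$.
\item There is a point $x_0 \in X(\FF_p)$ outside $Y$, and for each $m$
a point $x_m \in X_m(\FF_p)$ above it.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_0$ be an ordinary elliptic curve over $\FF_p$ whose endomorphism
ring is the maximal order $\OO_E$ of an imaginary quadratic field
(\cite{Wa}, Theorem 4.2).  Then $p$ splits in $E$.  Choose a real
quadratic field $F^+$, of discriminant prime to that of $E$, in which $p$
is inert, and put $F = EF^+$.  Choose a prime $\nu$ that is inert in $E$
and split in $F^+$.  Let $\overline{A}_0$ be $A_0$ with the conjugate
action of $\OO_E$, and let
$$A = (A_0 \times \overline{A}_0) \otimes_{\ZZ} \OO_{F^+}.$$
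This is an abelian fourfold with an action of $\OO_F$, and its Lie
algebra is free of rank one over $\OO_F/p$.  We polarize it by the tensor
product of $\lambda_0 \times \nu\lambda_0$ with the trace form of
$\OO_{F^+}$, where $\lambda_0$ is the principal polarization of $A_0$.
This polarization $\lambda$ has degree prime to $p$.

The canonical lift of $A_0$ gives a lift of $A$ to characteristic zero.
Its rational homology is a skew-Hermitian plane over $F$, a scalar
multiple of the diagonal form $\langle 1, -\nu \rangle$.  This plane has
signature $(1,1)$ at both real places of $F^+$.  It is anisotropic,
because $\nu$ has valuation one at a prime of $F^+$ that is inert in $F$.

Fix an integer $N_0 \geq 3$ prime to $p \deg \lambda$.  Consider the
moduli space over $\FF_p$ of abelian fourfolds $A'$ with an action of
$\OO_F$ and a compatible polarization of degree $\deg \lambda$, with Lie
algebra locally free of rank one over $\OO_F \otimes \OO$, and with an
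$\OO_F$-linear isomorphism $A[N_0] \cong A'[N_0]$ respecting Weil
pairings.  It has a rational point $x_0$ given by $A$.  Let $X$ be the
connected component of $x_0$, which is thus geometrically connected.
Over $\overline{\FF}_p$, it is a component of the special fiber of the
unitary Shimura variety attached to our plane, at a prime of good
reduction.  It is therefore a smooth surface (\cite{Ko}, section 5), and
it is projective because the plane is anisotropic (\cite{La}; see also
\cite{MP}, Theorems 1 and 2).  The determinant $\omega$ of the Hodge
bundle is ample on $X$ (\cite{FC}, V.2).  The Hasse invariant is a section of
$\omega^{p-1}$ that does not vanish at $x_0$, and we let $Y$ be its
divisor.  Then $Y$ is ample, and its support is the non-ordinary locus.

Let $\pp$ be a prime of $F$ over $p$.  The $p$-divisible group of $A'$ is
the product of $A'[\pp^{\infty}]$ and its dual.  Over $\overline{\FF}_p$
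the Lie algebra of $A'[\pp^{\infty}]$ is a sum of two lines, indexed by
the real places $\tau$ of $F^+$.  So the support of $Y$ is the union of
the two loci on which Verschiebung vanishes on one of these lines.  These
are the strata $X_{\tau,1}$ of~\cite{He}.  The results of section 4 of
that paper, for a Hermitian space of rank two and $i = 1$, say that
$X_{\tau,1}$ is a smooth curve, and that it has the same \'etale
cohomology as a $\PP^1$-bundle over a zero-dimensional Shimura variety.
Hence $X_{\tau,1}$ is a disjoint union of projective lines.  (See
also~\cite{TX}.)  Let $Y_1$ be the part of $Y$ supported on the first
stratum, and put $Y_2 = Y - Y_1$.

Every point of $Y$ is supersingular.  Indeed, $A'[\pp^{\infty}]$ has
height $4$ and dimension $2$, and its isoclinic parts have even height
because $\ZZ_{p^2}$ acts on them; so it is either ordinary or isoclinic
of slope $1/2$.  Some power of the Frobenius of a supersingular abelian
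variety over a finite field is a scalar.  We may therefore choose $k$ so
that (2) holds, and so that each component of $Y$ has a $k$-point at which
the Frobenius over $k$ is a scalar.

Now fix a prime $\ell \neq p$, and let $G \subset \GL_8(\ZZ_{\ell})$ be the
image of the arithmetic fundamental group of $X$ acting on the Tate
module of $A$.  Let $\gamma \in G$ be the Frobenius at $x_0$, and let $H$ be
the closed abelian subgroup generated by $\gamma$ and the scalars in $G$.
Let $H_m$ be the product of $H$ with the kernel of reduction modulo
$\ell^m$ on $G$, and let $X_m$ be the connected cover given by the $G$-set
$G/H_m$.  Then $[H_{m-1}:H_m] \leq \ell^{64}$.  Since $\gamma$ fixes the
trivial coset we obtain (4), and in particular $X_m$ is geometrically
connected.  The fundamental group of $\PP^1_k$ is topologically generated
by the Frobenius at any $k$-point, and scalars act trivially on $G/H_m$.
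This gives (3).

It remains to see that the degrees of the $X_m$ are unbounded, since (1)
then holds after we discard repetitions.  If they were bounded, then
$H = \bigcap H_m$ would equal some $H_m$.  As $\gamma$ is semisimple, the
rational Tate module on $X_m$ would be a sum of characters over
$\overline{\QQ}_{\ell}$.  Each of these is the product of a character of
finite order and a character of the Galois group of $\FF_p$ (\cite{De},
1.3.4).  At a point above $Y$ all ratios of Frobenius eigenvalues are
roots of unity, so the same would be true at $x_m$.  This is impossible,
as $A$ is ordinary.
\end{proof}

We fix such a tower once and for all, and write $v_m$ for the degree of
$X_m$ over $X$.  Thus $v_m \geq 2^m$ and $v_0 + \dots + v_m \leq 2v_m$.
Divisors and sheaves on $X$ are denoted by the same symbols as their
pullbacks to $X_m$.

A quantity is {\em bounded} if it has a bound independent of $m$.  The
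bound may depend on the tower, and on any integer parameters that have
been fixed.

\begin{definition}
Consider a family, indexed by $m$, of linear maps between vector spaces
of dimension $O(v_m)$ with given bases.  It is {\em local} if each
output coordinate depends on a bounded number of input coordinates.  It
is {\em fast} if it is computed by circuits of size $O(v_m)$ and depth
$O(m+1)$, using only additions and multiplications by constants.
\end{definition}

A local family has circuits of size $O(v_m)$ and bounded depth.  Both
classes are closed under sums and composition.

\section{Uniform estimates in the tower} \label{sec:uniform}

In this section and the next we work over $k$.  Put
$R_m(a) = H^0(X_m, \OO(aY))$.  We regard all the sheaves
$$\OO(i,j) = \OO(iY_1 + jY_2), \qquad i, j \in \ZZ,$$
as subsheaves of their union $\OO(*Y)$.

Call a vector bundle {\em \'etale trivial} if it becomes trivial on a
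finite \'etale cover.  This property is preserved by duals, tensor
products, exterior powers, pullback by Frobenius, and direct images under
finite \'etale maps.  The proof of the next lemma is a familiar use of
Frobenius; compare~\cite{Mu}.

\begin{lemma} \label{lemma:vanishing}
Let $\CE$ range over all \'etale trivial bundles on all the $X_m$.
\begin{enumerate}
\item For $b$ sufficiently negative, independently of $m$ and $\CE$, we
have $H^i(X_m, \CE(bY)) = 0$ for $i = 0, 1$.
\item Let $\CF$ be a coherent sheaf on $X$.  For $a$ sufficiently large,
independently of $m$ and $\CE$, we have
$H^i(X_m, \CE \otimes \CF(aY)) = 0$ for $i > 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking direct images, we may assume that $m = 0$.  Choose $t > 0$ such
that $\Omega^1_X$ embeds in a sum of copies of $\OO(tY)$.  We claim that if
$\CL$ is a line bundle with $\CL(-tY)$ ample, then
$H^i(X, \CE \otimes \CL^{-1}) = 0$ for $i = 0, 1$.

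An \'etale trivial bundle twisted by the inverse of an ample line bundle
has no sections, as one sees on a trivializing cover.  This settles
$i = 0$.  Let $\Fr$ be the absolute Frobenius.  The exact sequence
$0 \to \OO \to \Fr_*\OO \to \Fr_*\Omega^1_X$ shows that the kernel of
$$H^1(X, \CE \otimes \CL^{-1}) \to H^1(X, \Fr^*\CE \otimes \CL^{-p})$$
is a subquotient of
$H^0(X, \Fr^*\CE \otimes \CL^{-p} \otimes \Omega^1_X)$, which is zero
because $\CL^p(-tY)$ is ample.  Iterating, we embed
$H^1(X, \CE \otimes \CL^{-1})$ in
$H^1(X, (\Fr^e)^*\CE \otimes \CL^{-p^e})$ for every $e$.  The bundles
$(\Fr^e)^*\CE$ are all trivialized by one Galois cover.  Their descent
data are cocycles of a finite group with values in a general linear group
over a finite field, so they fall into finitely many isomorphism classes.
By Serre duality and Serre vanishing the last group is zero for large $e$,
and the claim follows.

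Taking $\CL = \OO(-bY)$ gives (1).  Taking
$\CL = (\Omega^2_X)^{-1}(aY)$ and applying Serre duality gives (2) for
$\CF = \OO$.  A general $\CF$ is a quotient of a sum of copies of some
$\OO(-jY)$, and (2) follows by descending induction on $i$.
\end{proof}

Let $\pi$ denote the map $X_m \to X_{m-1}$, and $\Tr$ its trace.

\begin{lemma} \label{lemma:dual}
There are integers $N$ and $c$ such that for each $m \geq 1$ one can find
$f_1, \dots, f_N, g_1, \dots, g_N \in R_m(c)$ satisfying
$$u = \sum_{j=1}^N f_j \Tr(g_j u)$$
for every rational function $u$ on $X_m$.
\end{lemma}

\begin{proof}
The bundle $\CE = \pi_*\OO$ on $X_{m-1}$ is \'etale trivial of rank
$\rho \leq \kappa$, and the trace form identifies it with its dual.  We
construct three maps $\theta_i: \OO^{\rho} \to \CE(t_iY)$, with $t_i$
bounded and nonnegative, such that the divisors $D_i$ of their
determinants have no common point.  Note that
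$\OO(D_i) \cong (\det \CE)(\rho t_i Y)$.

Let $\Sigma$ be a finite set of closed points of $X$.
Lemma~\ref{lemma:vanishing}, applied to its ideal sheaf, shows that for
some $t$ depending only on $\Sigma$, sections of $\CE(tY)$ can take
arbitrary values at the points above $\Sigma$.  So there is a map
$\OO^{\rho} \to \CE(tY)$ that is an isomorphism at all these points.

Apply this first to a set meeting every component of $Y$, to obtain
$\theta_1$.  Then $D_1$ contains no component of $Y$ in $X_{m-1}$.  Since
$\det \CE$ is numerically trivial, $D_1$ has bounded intersection number
with each such component.  The points of $D_1 \cap Y$ thus have bounded
degree over $k$.  As $k$ is finite, they lie above a finite subset of $X$
that is independent of $m$.  Use this subset to obtain $\theta_2$.  The
scheme $Z = D_1 \cap D_2$ misses the ample divisor $Y$, so it is finite,
and its ideal has a resolution
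$$0 \to \OO(-D_1-D_2) \to \OO(-D_1) \oplus \OO(-D_2) \to I_Z \to 0.$$
By Lemma~\ref{lemma:vanishing}, $H^1(\CE \otimes I_Z(t_3Y)) = 0$ for a
bounded $t_3$.  We can therefore choose $\theta_3$ to be an isomorphism
along $Z$.  (If $Z$ is empty, take $\theta_3 = \theta_1$.)

The Koszul complex of the surjection $\bigoplus_i \OO(-D_i) \to \OO$ is
exact.  By Lemma~\ref{lemma:vanishing} again, its terms have no higher
cohomology after twisting by $tY$, for a bounded $t \geq 0$.  Hence we can
write $1 = \gamma_1 + \gamma_2 + \gamma_3$ with
$\gamma_i \in H^0(\OO(tY - D_i))$.  By Cramer's rule
$\gamma_i\theta_i^{-1}$ maps $\CE$ into $\OO(tY)^{\rho}$, so each of its
components has the form $u \mapsto \Tr(gu)$ with $g \in R_m(t)$.  The
columns of $\theta_i$ lie in $R_m(t_i)$.  The identity
$\id = \sum_i \theta_i \circ (\gamma_i\theta_i^{-1})$ now proves the lemma,
with $N = 3\kappa$.
\end{proof}

Thus a function on $X_m$ is recorded by $N$ functions on $X_{m-1}$.  We
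now combine these into one.

\begin{proposition} \label{prop:pack}
There are integers $Q \geq 2$ and $c \geq 0$, and for each $m \geq 1$
maps of Zariski sheaves of $k$-vector spaces on $X_{m-1}$
$$\alpha: \pi_*\OO(*Y) \to \OO(*Y), \qquad
  \beta: \OO(*Y) \to \pi_*\OO(*Y),$$
such that $\beta\alpha = \id$ and, for all $i, j \in \ZZ$,
\begin{align*}
\alpha(\pi_*\OO(i,j)) & \subset \OO(Qi + c,\ Qj + c), \\
\beta(\OO(i,j)) & \subset
   \pi_*\OO(\lceil i/Q \rceil + c,\ \lceil j/Q \rceil + c).
\end{align*}
\end{proposition}

\begin{proof}
Let $N$, $f_j$, $g_j$ be as in Lemma~\ref{lemma:dual}, and let $Q$ be a
power of the order of $k$ with $Q^2 \geq N + 2$.  Let $R$ be the
coordinate ring of the smooth affine surface $X \setminus Y$.  Regarded
as a module over itself through the $Q$th power map, $R$ is projective
of rank $Q^2$.  By Serre's splitting theorem~\cite{Se}, it has a free
direct summand of rank $Q^2 - \dim R \geq N$.  So there are
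$e_1, \dots, e_N \in R$ and additive maps
$\varphi_1, \dots, \varphi_N: R \to R$ with
$$\varphi_j(u^Q w) = u\,\varphi_j(w), \qquad
  \varphi_j(e_i) = \delta_{ij}.$$
The $\varphi_j$ extend to endomorphisms of the sheaf $\OO(*Y)$ on $X$.  By
coherence they carry $\OO$ into $\OO(tY)$ for some $t$.  Direct image
under Frobenius commutes with \'etale base change, so they extend to
every $X_m$, with the same identities and the same $t$.  The first
identity then shows that they carry $\OO(i,i')$ into
$\OO(\lceil i/Q \rceil + t, \lceil i'/Q \rceil + t)$.  Put
$$\alpha(u) = \sum_j e_j \Tr(g_j u)^Q, \qquad
  \beta(w) = \sum_j f_j\,\varphi_j(w).$$
These maps are $k$-linear, and
$\beta\alpha(u) = \sum_j f_j \Tr(g_ju) = u$.  The required inclusions hold
because $e_j$, $f_j$ and $g_j$ have poles of bounded order.
\end{proof}

\section{Patching along the supersingular curves} \label{sec:patching}

For integers $a \geq b$, define sheaves on $X_m$ by
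\begin{align*}
\CK^0(a,b) & = \OO(a,a)/\OO(b,a) \ \oplus\ \OO(a,a)/\OO(a,b), \\
\CK^1(a,b) & = \OO(a,a)/\bigl(\OO(b,a) + \OO(a,b)\bigr),
\end{align*}
and put $\partial(w_1,w_2) = w_1 - w_2$.  As
$\OO(b,a) \cap \OO(a,b) = \OO(b,b)$, we have an exact sequence
\begin{equation} \label{eq:MV}
0 \to \OO(aY)/\OO(bY) \to \CK^0(a,b)
  \stackrel{\partial}{\to} \CK^1(a,b) \to 0.
\end{equation}
Let $K_m^i(a,b)$ be the space of global sections of $\CK^i(a,b)$.  We omit
$m$ when it is understood, and call the elements of $\partial K^0(a,b)$
{\em coboundaries}.

The two summands of $\CK^0(a,b)$ are line bundles on $(a-b)Y_1$ and
$(a-b)Y_2$.  So $K^0(a,b)$ is a direct sum indexed by the irreducible
components of $Y$ in $X_m$.  Similarly $K^1(a,b)$ is a direct sum indexed by
the points of $Y_1 \cap Y_2$, which we call {\em crossings}.  By
Proposition~\ref{prop:tower}(3), each component, with its infinitesimal
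neighborhoods, is a copy of one in $X$.  There are thus $O(v_m)$ summands,
each of bounded dimension, and each component contains a bounded number of
crossings.  We choose a basis in each summand.  Then $\partial$ is local.

If $a \leq a'$ and $b \leq b' \leq a'$, there is a natural local map of
complexes $K(a,b) \to K(a',b')$.  When $b = b'$ it is injective, since local
equations of $Y_1$ and $Y_2$ at a crossing form a regular sequence, and
we treat it as an inclusion.

\begin{lemma} \label{lemma:range}
There are integers $b_0 < 0 \leq a_0$ such that the following hold for all
$m$, all $a \geq a_0$ and all $b \leq b_0$.
\begin{enumerate}
\item For $i = 1,2$ and $e \geq 0$, the groups $H^1(eY_i, \OO(aY))$,
$H^1(eY_i, \OO(aY + Y_i))$ and $H^0(Y_i, \OO(bY))$ vanish.
\item $H^1(X_m, \OO(aY)) = 0$, and the kernel of $\partial$ on $K^0(a,b)$
is $R_m(a)$.
\item If $s \in K^1(a,b)$ is a coboundary in $K(a',b)$ for some
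$a' \geq a$, then it is a coboundary in $K(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove (1) on $X$.  Let $\Gamma$ be a component of $Y$.  It
has two disjoint copies in $X_1$, so $\Gamma^2 \leq 0$ by the Hodge index
theorem.  The structure sheaf of a multiple of $\Gamma$ is filtered by the
line bundles $\OO_{\Gamma}(-t\Gamma)$ with $t \geq 0$, which therefore have
nonnegative degree.  Since $\Gamma \cong \PP^1$ and $Y \cdot \Gamma > 0$,
the two groups $H^1$ vanish for large $a$, uniformly in $e$.  For $Y_i$
itself only finitely many $t$ occur, so the group $H^0$ vanishes for
sufficiently negative $b$.

Statement (2) follows from~(\ref{eq:MV}) and Lemma~\ref{lemma:vanishing}.
Finally, the connecting maps give injections
$$K^1(a,b)/\partial K^0(a,b) \hookrightarrow
  H^1(X_m, \OO(aY)/\OO(bY)) \hookrightarrow H^2(X_m, \OO(bY)),$$
the second because $H^1(X_m,\OO(aY)) = 0$.  These are compatible with
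increasing $a$, and the last group does not depend on $a$.  This proves (3).
\end{proof}

The next two lemmas show that both parameters can be changed by local
operations.

\begin{lemma} \label{lemma:poles}
Fix $a' \geq a \geq a_0$ and $b \leq b_0$.  There are local maps
$\tau: K^1(a',b) \to K^0(a',b)$ and $\rho: K^1(a',b) \to K^1(a,b)$ such that
$s = \partial\tau(s) + \rho(s)$ for all $s$.
\end{lemma}

\begin{proof}
We may assume that $a' = a+1$.  The surjection of sheaves
$$\frac{\OO(a+1,a+1)}{\OO(b,a+1)} \to
  \frac{\OO(a+1,a+1)}{\OO(b,a+1) + \OO(a+1,a)}$$
has kernel $\OO(a+1,a)/\OO(b,a)$, which is the restriction of
$\OO(aY + Y_1)$ to a multiple of $Y_1$.  By Lemma~\ref{lemma:range}(1) it is
surjective on global sections.  After subtracting some $\partial(w_1,0)$
from $s$, we may thus represent $s$ at each crossing by a germ of
$\OO(a+1,a)$.  Likewise the surjection
$$\frac{\OO(a+1,a)}{\OO(a+1,b)} \to
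  \frac{\OO(a+1,a)}{\OO(a+1,b) + \OO(a,a)}$$
has kernel $\OO(a,a)/\OO(a,b)$, and so is surjective on global sections.
After subtracting some $\partial(0,w_2)$, we may represent $s$ by germs of
$\OO(a,a)$; that is, $s \in K^1(a,b)$.  Every choice can be made linearly,
one component or one crossing at a time, so the resulting maps are local.
\end{proof}

\begin{lemma} \label{lemma:precision}
Fix $a \geq a_0$ and $b' \leq b \leq b_0$, and denote the map
$K(a,b') \to K(a,b)$ by a bar.  There is a local map
$$\psi: K^0(a,b) \oplus K^1(a,b') \to K^0(a,b')$$
with the following properties.
\begin{enumerate}
\item $\psi(\overline{w}, \partial w) = w$ for all $w \in K^0(a,b')$.
\item If $s \in K^1(a,b')$ is a coboundary, and $u \in K^0(a,b)$ satisfies
$\partial u = \overline{s}$, then $\partial\psi(u,s) = s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume that $b' = b-1$.  Let $w = (w_1,w_2)$, and let
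$\Gamma$ be a component of $Y$ in $X_m$, say of $Y_1$.  Suppose that
$\overline{w}$ vanishes on $\Gamma$ and on the components meeting $\Gamma$,
and that $\partial w$ vanishes at the crossings on $\Gamma$.  We claim that
$w_1$ vanishes on $\Gamma$.

Along $\Gamma$, we know that $w_1$ is a section of $\OO(b,a)/\OO(b-1,a)$.  At
a crossing on $\Gamma$, represent $w_1$ and $w_2$ by germs
$\tilde w_1 \in \OO(b,a)$ and $\tilde w_2 \in \OO(a,b)$.  Their difference
lies in $\OO(b-1,a) + \OO(a,b-1)$.  After changing $\tilde w_1$ by a germ of
$\OO(b-1,a)$, we therefore have
$\tilde w_1 \in \OO(b,a) \cap \OO(a,b) = \OO(b,b)$.  So along $\Gamma$,
$w_1$ is a section of the subsheaf $\OO(b,b)/\OO(b-1,b) = \OO_{Y_1}(bY)$.
It vanishes by Lemma~\ref{lemma:range}(1).

The claim says that the part of $w$ on $\Gamma$ is a linear function of a
bounded number of coordinates of $\overline{w}$ and $\partial w$.  Extend
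this function linearly to arbitrary values of those coordinates.  Doing so
for every $\Gamma$ defines $\psi$.

For (2), write $s = \partial w$.  By Lemma~\ref{lemma:range}(2),
$u - \overline{w}$ is the image of some $f \in R_m(a)$.  Applying (1) to
$w + f$ gives $\psi(u,s) = w + f$, whose coboundary is $s$.
\end{proof}

\begin{definition}
Let $a' \geq a \geq b$.  A {\em solver of type $(a,a',b)$} on $X_m$ is a
linear map $\sigma: K_m^1(a,b) \to K_m^0(a',b)$ such that
$\partial\sigma(s) = s$ for every coboundary $s \in K_m^1(a,b)$.
\end{definition}

\begin{lemma} \label{lemma:widen}
Fix $a, a_1 \geq a_0$ and $b \leq b_1 \leq b_0$.  There are local maps
$T_1, T_2, T_3$ such that if $\sigma$ is a solver of type $(a_0,a_1,b_1)$,
then $T_1 \sigma T_2 + T_3$ is a solver of type $(a,\max(a,a_1),b)$.
\end{lemma}

\begin{proof}
Let $s \in K^1(a,b)$ be a coboundary.  By Lemma~\ref{lemma:poles} we have
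$s = \partial\tau(s) + \rho(s)$ with $\rho(s) \in K^1(a_0,b)$, and $\rho(s)$
is a coboundary in $K(a_0,b)$ by Lemma~\ref{lemma:range}(3).  Apply $\sigma$
to its image in $K^1(a_0,b_1)$, and call the result $u$.  By
Lemma~\ref{lemma:precision}(2), the element $\psi(u,\rho(s))$ of
$K^0(a_1,b)$ has coboundary $\rho(s)$.  So
$s \mapsto \tau(s) + \psi(u,\rho(s))$ is a solver of the required form.
\end{proof}

The point of this lemma is that $\sigma$ is used only once, however large
$a$ and $-b$ may be.

\begin{theorem} \label{thm:solver}
There are integers $a_1 \geq a_0$ and $b_1 \leq b_0$ such that for any fixed
$a \geq a_1$ and $b \leq b_1$, the surfaces $X_m$ admit a fast family of
solvers of type $(a,a,b)$.
\end{theorem}

\begin{proof}
Let $Q$ and $c$ be as in Proposition~\ref{prop:pack}.  Put
$$b_1 = b_0 - 2c, \qquad a_2 = Qa_0 + c, \qquad b_2 = Qb_1 + c.$$
Then $a_2 \geq a_0$, $b_2 \leq b_1$, and $\lceil b_2/Q \rceil + c \leq b_0$.
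As $Q \geq 2$, we can choose $a_1 \geq a_2$ with
$\lceil a_1/Q \rceil + c \leq a_1$.  By Lemma~\ref{lemma:widen}, it suffices
to construct a fast family of solvers $\sigma_m$ of type $(a_0,a_1,b_1)$.
For $\sigma_0$ we take any solver.

Let $m \geq 1$.  By our choice of constants, and the exactness of $\pi_*$,
the maps of Proposition~\ref{prop:pack} induce maps of complexes
$$K_m(a_0,b_1) \stackrel{\alpha}{\to} K_{m-1}(a_2,b_2) \subset
  K_{m-1}(a_1,b_2) \stackrel{\beta}{\to} K_m(a_1,b_0).$$
Since $\beta\alpha = \id$, the composite is the natural map.  Being induced
by maps of sheaves on $X_{m-1}$, both $\alpha$ and $\beta$ relate the
summand of a component or crossing of $X_{m-1}$ only to the at most $\kappa$
summands above it.  So they are local.

Lemma~\ref{lemma:widen} turns $\sigma_{m-1}$ into a solver $\sigma'$ of type
$(a_2,a_1,b_2)$ on $X_{m-1}$.  If $s \in K_m^1(a_0,b_1)$ is a coboundary,
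then so is $\alpha(s)$, and hence
$\partial\beta\sigma'\alpha(s) = \beta\alpha(s)$ is the image of $s$ in
$K_m^1(a_1,b_0)$.  By Lemma~\ref{lemma:precision}(2), the formula
$$\sigma_m(s) = \psi\bigl(\beta\sigma'\alpha(s),\, s\bigr)
  \in K_m^0(a_1,b_1)$$
defines a solver of type $(a_0,a_1,b_1)$ on $X_m$.

None of the parameters depends on $m$.  Thus
$\sigma_m = T_1\sigma_{m-1}T_2 + T_3$ for local families $T_i$, and a circuit
for $\sigma_m$ is obtained from one for $\sigma_{m-1}$ by adding $O(v_m)$
gates in a bounded number of layers.  Its size is
$O(v_0 + \dots + v_m) = O(v_m)$, and its depth is $O(m+1)$.
\end{proof}

\section{Restriction to a curve} \label{sec:curve}

We return to the ground field $\FF_p$.  By Poonen's Bertini theorem with
prescribed jets (\cite{Po}, Theorem 1.2), for some $d > 0$ there is a smooth
curve $C_0 \in |dY|$ that passes through $x_0$, contains no component of
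$Y$, and misses all crossings.  Let $z$ be a function with divisor
$C_0 - dY$, and let $C_m$ be the preimage of $C_0$ in $X_m$.  It is a smooth
projective curve containing $x_m$.  It is geometrically connected, being an
ample divisor on $X_m$, and its genus $g_m$ satisfies
$g_m - 1 = v_m(g_0 - 1)$.

Let $S$ be the divisor cut out by $Y$ on $C_m$.  Its degree is $s_0v_m$,
where $s_0 = C_0 \cdot Y$.  By Proposition~\ref{prop:tower}(3), its points
have bounded degree and bounded multiplicity.  Let $B$ be the ring of
regular functions on $C_m \setminus S$.  We embed it in the product $L$ of
the completions of the function field of $C_m$ at the points of $S$.  For
$a \in \ZZ$, let $\Lambda_a \subset L$ consist of the elements whose divisor
on $S$ is at least $-aS$.  Then $\Lambda_a\Lambda_{a'} = \Lambda_{a+a'}$, and
$B \cap \Lambda_a = H^0(C_m, \OO(aS))$ is zero for $a < 0$.  For fixed
$a \geq b$, the space $\Lambda_a/\Lambda_b$ is a sum of spaces of bounded
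dimension, indexed by the points of $S$.  We choose a basis in each of them.

\begin{proposition} \label{prop:projector}
There are integers $b < 0 < a$, and for each $m$ a linear map
$\Pi: L \to B$ that is the identity on $B$, such that:
\begin{enumerate}
\item $\Lambda_b \subset \ker \Pi \subset \Lambda_a$.
\item For each fixed $r \geq \max(a,-b)$, the endomorphisms of
$\Lambda_r/\Lambda_{-r}$ induced by $\Pi$ form a fast family.
\end{enumerate}
\end{proposition}

\begin{proof}
Condition (1) says that $\Pi(\Lambda_b) = 0$ and $(1-\Pi)L \subset \Lambda_a$.
It suffices to construct $\Pi$ after extending scalars to $k$.  Indeed, we can
then restrict it to $L$ and compose with $\id \otimes t$, where
$t: k \to \FF_p$ is $\FF_p$-linear and $t(1) = 1$.  This preserves (1), and
each operation in $k$ costs a bounded number of operations in $\FF_p$.  So we
work over $k$.  Put $a = a_1 + d$ and $b = b_1$, and write $\sigma$ for any of
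the fast solvers of Theorem~\ref{thm:solver}.

Let $a' \geq a$ and $b' \leq b$.  Restriction to $C_m$ gives a sequence
\begin{equation} \label{eq:restrict}
0 \to K^0(a'-d,b'-d) \stackrel{z}{\to} K^0(a',b') \to
\Lambda_{a'}/\Lambda_{b'} \to 0,
\end{equation}
which is exact by Lemma~\ref{lemma:range}(1).  Working one component at a
time, we choose a local section $\iota$ of the surjection.  Since $C_m$ misses
the crossings, multiplication by $z$ is an isomorphism from $K^1(a'-d,b'-d)$
to $K^1(a',b')$, with local inverse.

We first define $\Pi$ on $\Lambda_a$.  For $u \in \Lambda_a/\Lambda_b$, put
$$w = \iota u - z\,\sigma(z^{-1}\partial\iota u) \in K^0(a,b).$$
The element $w - \sigma\partial w$ is killed by $\partial$, so it lies in
$R_m(a)$.  Let $\Pi_0(u) \in B \cap \Lambda_a$ be its restriction to $C_m$.
By Lemma~\ref{lemma:precision}(1), the image in $K^0(a,-r)$ of an element of
$R_m(a)$ is a local function of its image in $K^0(a,b)$.  So $\Pi_0$ is fast
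as a map to $\Lambda_a/\Lambda_{-r}$.

Suppose that $u$ is the class of some $f \in B \cap \Lambda_a$.  Since
$H^1(X_m, \OO((a-d)Y)) = 0$, we can lift $f$ to $\tilde f \in R_m(a)$.
By~(\ref{eq:restrict}) we have $\iota u - \tilde f = zw'$ for some $w'$, so
that $z^{-1}\partial\iota u = \partial w'$ is a coboundary.  It follows that
$\partial w = 0$.  As $w$ restricts to $u$, we get
$\Pi_0(u) - f \in B \cap \Lambda_b = 0$.  Thus $\Pi_0$, viewed as a map on
$\Lambda_a$, is the identity on $B \cap \Lambda_a$.

Next let $u \in \Lambda_r/\Lambda_{-r}$.  By Lemma~\ref{lemma:poles} we can
write $s = z^{-1}\partial\iota u$ as $\partial\tau(s) + \rho(s)$, with
$\rho(s) \in K^1(a-d,-r-d)$.  Put $w = \iota u - z\tau(s)$.  Then $w$
restricts to $u$, and $\partial w = z\rho(s)$ lies in $K^1(a,-r)$, where it is
a coboundary by Lemma~\ref{lemma:range}(3).  Using the solver of type
$(a,a,-r)$, we obtain an element $w - \sigma\partial w$ of $R_m(r)$.  Its
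restriction $I(u) \in B$ satisfies $I(u) \equiv u$ modulo $\Lambda_a$, and $I$
is fast as an endomorphism of $\Lambda_r/\Lambda_{-r}$.

As $r$ is arbitrary, this shows that $L = B + \Lambda_a$.  There is therefore
a unique linear map $\Pi$ that is the identity on $B$ and equals $\Pi_0$ on
$\Lambda_a$.  It satisfies (1), and (2) follows from the formula
$\Pi(u) = I(u) + \Pi_0(u - I(u))$.
\end{proof}

\section{Multiplication circuits} \label{sec:mult}

Let $q$ be a power of $p$.  We extend scalars from $\FF_p$ to $\FF_q$ in
$C_m$, $S$, $B$, $L$ and $\Pi$, without changing the notation.
Proposition~\ref{prop:projector} remains true, with the same $a$ and $b$ and
the same circuits.  All bounds in this section are independent of $q$.

\begin{proposition} \label{prop:algebra}
Fix an integer $r_0$.  Let $P \in B$ be a function whose divisor of poles
$\Delta$ satisfies $(a-b)S \leq \Delta \leq r_0S$.  Then the algebra $B/PB$
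has a basis in which multiplication is computed by a circuit of size $O(v_m)$
and depth $O(m+1)$.  The constants depend only on $p$ and $r_0$.
\end{proposition}

\begin{proof}
Put $W = \ker \Pi$, so that $L = B \oplus W$.  The function $P$ is a unit in
$L$, and our hypothesis on $\Delta$ gives
\begin{equation} \label{eq:chain}
\Lambda_b \subset W \subset \Lambda_a \subset P\Lambda_b \subset PW.
\end{equation}
Since $L = PB \oplus PW$, we have $B = PB \oplus V$ with $V = B \cap PW$.  So
$V$ is a set of representatives for $B/PB$, and has dimension $\deg \Delta$.
The representative of $f \in B$ is
$$\operatorname{rem}(f) = f - P\,\Pi(f/P).$$

We need coordinates on $V$.  Choose complements
$$\Lambda_a = M_0 \oplus \Lambda_b, \qquad
  P\Lambda_b = M_1 \oplus \Lambda_a,$$
one point of $S$ at a time, and denote the projections to $M_0$ and $M_1$ by
$[\ ]_0$ and $[\ ]_1$.  For $u_0 \in M_0$ and $u_1 \in M_1$, put
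$$w = [u_0 - \Pi u_0]_0, \qquad
  \Phi(u_0,u_1) = \Pi u_0 + \Pi(Pw + u_1).$$
Write $f = \Phi(u_0,u_1)$.  By~(\ref{eq:chain}), we have $w \in W$ and
$Pw + u_1 \in PW$.  Since $\Pi u_0 \in \Lambda_a$ and
$(1-\Pi)L \subset \Lambda_a$, we also have
$$f \equiv Pw + u_1 \pmod{\Lambda_a}.$$
Hence $f \in V$.  The same congruence lets us recover $w$, $u_1$ and $u_0$ from
$f$, in this order:
\begin{equation} \label{eq:inverse}
w = [f/P]_0, \qquad u_1 = [f - Pw]_1, \qquad
u_0 = w + [f - \Pi(Pw + u_1)]_0.
\end{equation}
Thus $\Phi: M_0 \oplus M_1 \to V$ is injective.  Its source has dimension
$\dim P\Lambda_b/\Lambda_b = \deg \Delta$, so it is an isomorphism.  Choose a
basis of $M_0 \oplus M_1$, again one point of $S$ at a time, and transport it to
$B/PB$ by $\Phi$.  In this basis, multiplication is the map
$$(\xi,\eta) \mapsto
  \Phi^{-1}\bigl(\operatorname{rem}(\Phi(\xi)\Phi(\eta))\bigr).$$

This formula, with~(\ref{eq:inverse}) for $\Phi^{-1}$, consists of a bounded
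number of steps.  Each step is a sum, a product, a multiplication by $P$ or
$P^{-1}$, a projection $[\ ]_i$, or an application of $\Pi$.  All the elements of
$L$ that occur lie in $\Lambda_h$, where $h = 2(a + r_0)$.  If two elements of
$\Lambda_h$ are known modulo $\Lambda_{-j}$, with $j \geq 0$, then their product
is known modulo $\Lambda_{h-j}$.  Moreover $\Pi$ and the projections depend only
on the class of their argument modulo $\Lambda_b$.  The whole computation can
therefore be carried out in $\Lambda_r/\Lambda_{-r}$, for an $r$ depending only on
$h$ and $b$.  There $\Pi$ is fast by Proposition~\ref{prop:projector}.  Every other
step acts separately at each point of $S$, on a bounded number of coordinates, and
so takes $O(v_m)$ gates and bounded depth.
\end{proof}

To choose $P$ we use a standard consequence of the Riemann hypothesis for curves.

\begin{lemma} \label{lemma:prime}
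There is an absolute constant $n_0$ with the following property.  Let $C$ be a
smooth, projective, geometrically connected curve of genus $g$ over $\FF_q$, with
a rational point $x$.  If $n \geq \max(n_0, 8g)$, then every divisor of degree $n$
on $C$ is linearly equivalent to a closed point.
\end{lemma}

\begin{proof}
The group $\Pic(C)/\ZZ x$ has order at most $(1 + \sqrt{q})^{2g} \leq q^{3g}$.
For $y \in C(\FF_{q^n})$, let $D_y$ be the divisor of degree $n$ obtained by
summing the translates of $y$ under the Galois group of $\FF_{q^n}/\FF_q$.  By
Weil's theorem~\cite{We}, the sum $\sum_y \chi(D_y)$ has absolute value at most
$2gq^{n/2}$ for each nontrivial character $\chi$ of $\Pic(C)/\ZZ x$, and is at least
$q^n - 2gq^{n/2}$ for the trivial character.  So at least $q^{n-3g} - 2gq^{n/2}$
points $y$ have $D_y$ in a given class of degree $n$.  At most $n(2g+2)q^{n/2}$
points are defined over a proper subfield of $\FF_{q^n}$ containing $\FF_q$.  Since
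$q^{n/2-3g} \geq 2^{n/8}$, the first number exceeds the second for large $n$.  For
any remaining $y$, the divisor $D_y$ is a closed point.
\end{proof}

\begin{theorem} \label{thm:main}
For each prime $p$ there is a constant $c_p$ with the following property.  For
every power $q$ of $p$ and every $n \geq 2$, there is a basis of $\FF_{q^n}$ over
$\FF_q$, and a circuit over $\FF_q$ of size at most $c_p n$ and depth at most
$c_p \log n$, that computes the coordinates of $\xi\eta$ in this basis from those
of $\xi$ and $\eta$.
\end{theorem}

\begin{proof}
In any basis there is a circuit of size $O(n^3)$, so we may assume that $n$ is
large in terms of $p$.  Put $\mu = \max(8g_0, (a-b)s_0)$ and $r_0 = \mu\kappa$, and
let $m$ be the largest integer with $\mu v_m \leq n$.  Then $n < r_0v_m$, and so
$$8g_m \leq n, \qquad \deg\,(a-b)S \leq n < \deg r_0S.$$
Let $\delta$ be a bound, independent of $m$ and $q$, for the degrees of the points
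of $S$.  Passing from $(a-b)S$ to $r_0S$ by adding one point at a time, we find a
divisor $\Delta$ between them of degree $n + i$, where $0 \leq i < \delta$.

By Lemma~\ref{lemma:prime}, $\Delta - ix_m$ is linearly equivalent to a closed point
$y$ of degree $n$.  As $n > \delta$, this point is neither $x_m$ nor a point of $S$.
Recall also that $x_m$ is not in $S$.  Let $P$ be a function with divisor
$y + ix_m - \Delta$.  Then $P \in B$, its divisor of poles is $\Delta$, and
$$B/PB \cong \FF_{q^n} \times \FF_q[t]/(t^i).$$
Since $2^m \leq v_m \leq n$, Proposition~\ref{prop:algebra} gives a basis of this
algebra with a multiplication circuit of size $O(n)$ and depth $O(\log n)$.

Among these $n+i$ basis vectors, choose $n$ whose images form a basis of
$\FF_{q^n}$.  To multiply in this basis, set the other $i$ coordinates of each factor
to zero, multiply in $B/PB$, and project to $\FF_{q^n}$.  The matrix of the projection
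is an identity matrix with $i$ further columns.  It therefore costs at most
$2\delta n$ gates, in bounded depth.
\end{proof}

\begin{corollary}
For every $n$, the elements of $\FF_{2^n}$ can be identified with strings of $n$
bits in such a way that addition is bitwise addition modulo $2$, and every circuit
of size $s$ over $\FF_{2^n}$ is simulated by a Boolean circuit of size $O(ns)$.
\end{corollary}

\begin{proof}
Take $q = 2$ in Theorem~\ref{thm:main}, and simulate one gate at a time.
\end{proof}

\begin{remark}
Neither bound in Theorem~\ref{thm:main} can be improved by more than a constant
factor.  In any basis the $n$ coordinates of a product are distinct nondegenerate
bilinear forms.  So a circuit needs at least $n$ gates; and as each output depends
on all $2n$ inputs, its depth is at least $\log_2(2n)$.
\end{remark}

\end{document}
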